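# Maximal-error capacity of the Gaussian and binary adder multiple-access channels

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the Gaussian multiple-access channel has a strictly smaller capacity region under maximal error than under average error, for every number of users N ≥ 2 and all positive powers. We also determine the maximal-error region exactly near its unique sum-rate-optimal point, where time division is optimal. A discrete form of the method lowers the best upper bound on the zero-error sum capacity of the binary adder channel from 1.4801 to 1.4619 bits.

## 1. Problems and results

### 1.1 The Gaussian channel

User $i\in\{1,\dots,N\}$ has $M_i$ messages and a deterministic encoder $f_i$ into $\mathbb R^n$, with $|f_i(u)|^2\le nP_i$ for every $u$. The receiver sees $\sum_i f_i(u_i)+Z$, where $Z\sim\mathcal N(0,I)$. The *maximal error* is the largest decoding error probability over all message tuples.

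For $\varepsilon\in[0,1)$, let $\mathcal C_\varepsilon$ be the closure of the set of rate tuples achievable with asymptotic maximal error at most $\varepsilon$. Gaussian rates are in nats. Put
$$P=\sum_iP_i,\qquad C_\Sigma=\tfrac12\ln(1+P),\qquad r_i(\alpha)=\tfrac\alpha2\ln\Big(1+\frac{P_i}{\alpha}\Big).$$

**Previous results.** Under average error the capacity region is the Cover–Wyner region [1]. Its sum-rate face $\sum_iR_i=C_\Sigma$ has dimension $N-1$. Fong and Tan [2] proved the strong converse for this region, so it contains every $\mathcal C_\varepsilon$. Their work has since been refined at second order [3, 4]. In the other direction, $\mathcal C_0$ contains the time-division region
$$\mathcal T=\Big\{R\ge0:\ R_i\le r_i(\alpha_i)\text{ for some }\alpha_i\ge0\text{ with }\sum_i\alpha_i\le1\Big\}.$$
This region meets the sum-rate face at $R^*=(C_\Sigma P_i/P)_i$.

Dueck [5] found a discrete channel for which the two error criteria give different regions. For the Gaussian channel, a footnote in [2] records the maximal-error region as open. I know of no earlier first-order outer bound better than Cover–Wyner, and so of no proof that the two regions differ.

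Define
$$\phi(S)=\tfrac12\Big[\ln(1+S)-\frac S{1+S}\Big]>0\qquad(S>0).$$

**Theorem 1.** Let $N\ge2$ and $P_1,\dots,P_N>0$. There is $\delta=\delta(N,P)\in(0,P/2)$ such that the following hold for every $\varepsilon\in[0,1)$.

**(a)** If $|S_i-P|<\delta$ for all $i$, then every code with maximal error at most $\varepsilon$ satisfies
$$\sum_i\frac1{\phi(S_i)}\Big(\ln M_i-\frac{nP_i}{2(1+S_i)}\Big)\le n+O(\sqrt n).$$
The implied constant depends only on $\varepsilon,N,P$.

**(b)** On the open neighbourhood $\mathcal U=\{(r_i(\alpha_i))_i:\ |P_i/\alpha_i-P|<\delta\text{ for all }i\}$ of $R^*$,
$$\mathcal C_\varepsilon\cap\mathcal U=\mathcal T\cap\mathcal U .$$

**(c)** There is $b>0$ such that every $R\in\mathcal C_\varepsilon$ satisfies $\sum_iR_i\le C_\Sigma-b|R-R^*|^2$.

Thus $R^*$ is the only point of the Cover–Wyner sum-rate face that is achievable under maximal error. In particular, none of the successive-decoding corner points is achievable.

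### 1.2 The binary adder channel

For a deterministic channel, vanishing maximal error amounts to unique decodability. Sets $\mathcal A,\mathcal B\subseteq\{0,1\}^n$ form a *uniquely decodable pair* if the sums $x+y\in\mathbb Z^n$, for $(x,y)\in\mathcal A\times\mathcal B$, are distinct. Let $C_{\rm add}$ be the supremum of $n^{-1}\log_2|\mathcal A||\mathcal B|$ over such pairs.

Lindström [6] proved $C_{\rm add}\le3/2$ in 1969. This stood until 2026, when Zhang [7] obtained about $1.4884$. The best bounds I know are those of Yu [8]:
$$1.318639<C_{\rm add}<1.480064.$$

**Theorem 2.** $C_{\rm add}<1.4619$.

### 1.3 The method

A maximal-error code remains decodable under every joint law of the messages. One may therefore change the dependence between the inputs at a small cost in entropy, by acting on coarse observations of the codewords. A hypothesis test against a Gaussian output law then sees only the resulting second moments.

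We use this freedom to make the input correlation *negative*. A perturbation of strength $\rho$ lowers the received energy by order $\rho$ and costs entropy of order $\rho^2$. This improves the converse unless the users occupy orthogonal subspaces, as in time division. Our coarse observations are Gaussian in Theorem 1 and are individual coordinates in Theorem 2. The argument of Fong and Tan [2] also applies a hypothesis test against a Gaussian output law to a maximal-error code; it builds on the wringing technique of Dueck and Ahlswede [9] to make the input correlation vanish.

## 2. Three lemmas

Matrix norms and inner products are Frobenius. All projections are orthogonal.

The first lemma is the hypothesis-testing converse, with the variance estimate of Polyanskiy and Verdú [10].

**Lemma 3.** Take a code with maximal error at most $\varepsilon<1$. Let $U=(U_1,\dots,U_N)$ be a message tuple with any joint law, and let $V=\sum_if_i(U_i)$. Then
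$$H(U)\le I(V;V+Z)+O(\sqrt n),$$
with a constant depending only on $\varepsilon,N,P$.

*Proof.* Let $Q$ be the law of $V+Z$. Fix a tuple $u$ with codeword sum $v$, and let $\iota_v=\ln\frac{d\mathcal N(v,I)}{dQ}$. Its gradient is
$$\nabla\iota_v(y)=v-\mathbb E[V\mid V+Z=y],$$
which has norm at most $d=2\sqrt{nNP}$. By the Gaussian Poincaré inequality, $\iota_v(v+Z)$ has variance at most $d^2$. Its mean is $D_v=D(\mathcal N(v,I)\|Q)$.

By Chebyshev's inequality, with probability at least $(1-\varepsilon)/2$ the decoder outputs $u$ and also $\iota_v(v+Z)\le D_v+d\sqrt{2/(1-\varepsilon)}$. Let $\hat Q(u)$ be the probability that the decoder outputs $u$ when its input has law $Q$. Changing measure gives
$$\hat Q(u)\ge\tfrac{1-\varepsilon}2\exp\big(-D_v-d\sqrt{2/(1-\varepsilon)}\big).$$
Now use $H(U)\le-\mathbb E\ln\hat Q(U)$ and $\mathbb ED_V=I(V;V+Z)$. ∎

The second lemma attaches to each codebook a Gaussian observation $G$ and a random matrix $\Theta$. Informally, $\Theta$ describes the subspace that the codebook uses.

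**Lemma 4.** Let $X\in\mathbb R^n$ be finitely supported, with mean zero and covariance $\Gamma$. For $S>0$ put
$$\phi=\phi(S),\qquad s=\frac{4(1+S)\phi}S,\qquad\sigma=\frac{\sqrt3}2s.$$
There exist, jointly distributed with $X$, a vector $G\sim\mathcal N(0,I)$ and a bounded positive semidefinite random matrix $\Theta$ with the following properties. Here $A=\mathbb E\Theta$, and $\Pi$ is any projection.

**(i)** $\displaystyle I(X;X+Z)=\frac{\operatorname{tr}\Gamma}{2(1+S)}+\phi\,\mathbb E\big[2\operatorname{tr}\Theta-\|\Theta\|^2\big]$.

**(ii)** $\operatorname{tr}(\Pi\Gamma)\le s\operatorname{tr}(\Pi A)+2(1+S)\phi\,\mathbb E\|\Theta\Pi\|^2$.

**(iii)** The expansion of $\mathbb E[X\mid G]$ by Hermite degree is $\sigma AG+\sum_{k\ge2}\psi_k(G)$, where
$$\sum_{k\ge2}\tfrac1k\,\mathbb E|\psi_k(G)|^2\le\sigma^2\,\mathbb E\|\Theta-A\|^2 .$$

**(iv)** Let $0\le\rho\le1$ and $\tilde G=-\rho\Pi G+(I-\rho^2\Pi)^{1/2}G'$, where $G'\sim\mathcal N(0,I)$ is independent of $(X,G)$. Then
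$$I(X;\tilde G)\le\tfrac12\rho^2s\operatorname{tr}(\Pi A).$$

*Proof.* Observe $\xi_t=tX+W_t$ for $0\le t\le1$, where $W$ is an independent standard Brownian motion. This is Eldan's stochastic localization [11]. Let $\mathcal F_t$ be the filtration of $\xi$, and put $m_t=\mathbb E[X\mid\mathcal F_t]$ and $\Gamma_t=\operatorname{Cov}(X\mid\mathcal F_t)$.

We use three standard facts of filtering theory [11, 12]. The innovation $B_t=\xi_t-\int_0^tm_u\,du$ is an $\mathcal F_t$-Brownian motion, and
$$dm_t=\Gamma_t\,dB_t,\qquad I(X;X+Z)=\tfrac12\int_0^1\mathbb E\operatorname{tr}\Gamma_t\,dt.$$
Since $\Gamma-\mathbb E\Gamma_t=\mathbb E\,m_tm_t^{\mathsf T}$, the Itô isometry gives
$$\mathbb E\Gamma_t=\Gamma-\int_0^t\mathbb E\Gamma_u^2\,du.\tag{1}$$

Define
$$\ell(t)=\frac S{1+tS},\qquad\gamma(t)=\frac{(1-t)(1+tS)}{2(1+S)}.$$
Direct calculation gives
$$\gamma'=2\gamma\ell-\tfrac12,\qquad\int_0^1\gamma\ell^2\,dt=\phi,\qquad\frac{\gamma\ell}\phi=\frac{2(1-t)}s.$$
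Let $\tau\in[0,1]$ be an independent time with density $\gamma\ell^2/\phi$. Set
$$\Theta=\frac{\Gamma_\tau}{\ell(\tau)},\qquad G=\sqrt3\int_0^1(1-t)\,dB_t.$$
Then $G$ is standard Gaussian, and
$$sA=\int_0^12(1-t)\,\mathbb E\Gamma_t\,dt.\tag{2}$$

(i) Substitute $\frac12=2\gamma\ell-\gamma'$ in the formula for $I(X;X+Z)$ and integrate by parts using (1). The result is
$$\gamma(0)\operatorname{tr}\Gamma+\int_0^1\gamma\,\mathbb E\big[2\ell\operatorname{tr}\Gamma_t-\|\Gamma_t\|^2\big]dt,$$
which is (i).

(ii) Equations (1) and (2) give $\Gamma=sA+\int_0^1(1-t)^2\,\mathbb E\Gamma_t^2\,dt$. Take the trace against $\Pi$ and use $(1-t)^2\le2(1+S)\gamma(t)$.

(iii) Let $h:\mathbb R^n\to\mathbb R^n$ be a polynomial map, with Jacobian $\nabla h$. The martingale $\mathbb E[h(G)\mid\mathcal F_t]$ has differential $\sqrt3(1-t)\,\mathbb E[\nabla h(G)\mid\mathcal F_t]\,dB_t$. Hence
$$\mathbb E\langle X,h(G)\rangle=\mathbb E\langle m_1,h(G)\rangle=\sqrt3\int_0^1(1-t)\,\mathbb E\langle\Gamma_t,\nabla h(G)\rangle\,dt=\sigma\,\mathbb E\langle\Theta,\nabla h(G)\rangle .$$
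Linear maps $h$ identify the degree-one term as $\sigma AG$.

Next take $h=\sum_{k=2}^L\psi_k/k$. Then $\mathbb E\nabla h(G)=0$, so $\Theta$ may be replaced by $\Theta-A$. Also
$$\mathbb E\langle X,h(G)\rangle=\sum_{k=2}^L\tfrac1k\mathbb E|\psi_k(G)|^2=\mathbb E\|\nabla h(G)\|^2 .$$
Apply Cauchy–Schwarz and let $L\to\infty$.

(iv) Take another independent Brownian motion $W'$, and put $\tilde B=-\rho\Pi B+(I-\rho^2\Pi)^{1/2}W'$. We may realize $\tilde G$ as $\sqrt3\int_0^1(1-t)\,d\tilde B_t$.

Given $X$, the process $\tilde B$ is a standard Brownian motion plus the bounded adapted drift $-\rho\Pi(X-m_t)$. By Girsanov's theorem and data processing, its relative entropy from Wiener measure is at most half the expected energy of this drift. Therefore
$$I(X;\tilde G)\le\frac{\rho^2}2\int_0^1\operatorname{tr}(\Pi\,\mathbb E\Gamma_t)\,dt .$$
The integrand is nonincreasing by (1), so inserting the weight $2(1-t)$ cannot decrease the integral. Now use (2). ∎

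The third lemma rounds nearly orthogonal matrices to an orthogonal decomposition. Statements of this kind are familiar from the rounding of quantum measurements.

**Lemma 5.** Let $A_1,\dots,A_N$ be positive semidefinite. Put $c=\sum_{i<j}\operatorname{tr}(A_iA_j)$ and $\Delta=I-\sum_iA_i$. There are mutually orthogonal projections $\Pi_i$ with $\sum_i\Pi_i=I$ and
$$\sum_i\|A_i-\Pi_i\|^2\le C_N\,(c+\|\Delta\|^2),$$
where $C_N$ depends only on $N$.

*Proof.* Put $\eta^2=c+\|\Delta\|^2$. For a symmetric matrix $H$, let $[H]$ be its spectral projection onto $[\frac12,\infty)$. This is a nearest projection to $H$, because $\|H-\Pi\|^2=\|H\|^2+\operatorname{tr}\Pi(I-2H)$.

Let $T_i=[A_i]$. Since $T_i\preceq2A_i$, we have $\|T_iT_j\|^2=\operatorname{tr}(T_iT_j)\le4c$ for $i\ne j$.

In an eigenbasis of $A_i$, let $x,y,z$ be corresponding diagonal entries of $A_i$, $\sum_{j\ne i}A_j$ and $\Delta$. Thus $x,y\ge0$ and $x+y+z=1$. Put $r=\min(x,|1-x|)$. If $x\ge1$, then $r\le|z|$. If $x<1$, then
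$$r^2\le r(y+|z|)\le xy+\tfrac12r^2+\tfrac12z^2.$$
In both cases $r^2\le2xy+z^2$. Summing over the diagonal gives $\|A_i-T_i\|^2\le2\eta^2$.

For $i<N$, suppose that mutually orthogonal $\Pi_j$ with $\|\Pi_j-T_j\|=O_N(\eta)$ have been chosen for all $j<i$. Let $Q=I-\sum_{j<i}\Pi_j$. Then
$$\|T_i-QT_iQ\|\le2\|(I-Q)T_i\|\le2\sum_{j<i}\big(\|\Pi_j-T_j\|+\|T_jT_i\|\big)=O_N(\eta).$$
Set $\Pi_i=[QT_iQ]\preceq Q$. The nearest-projection property gives $\|\Pi_i-T_i\|\le2\|T_i-QT_iQ\|=O_N(\eta)$.

Finally set $\Pi_N=I-\sum_{j<N}\Pi_j$. Then $\|\Pi_N-A_N\|\le\|\Delta\|+\sum_{j<N}\|\Pi_j-A_j\|=O_N(\eta)$. ∎

## 3. Proof of Theorem 1

### Part (a)

Let $\delta<P/2$, to be fixed at the end. The letter $C$ denotes constants that depend only on $N$ and $P$.

Let $U_i$ be a uniform message, and let $X_i=f_i(U_i)-\mathbb Ef_i(U_i)$. Its covariance $\Gamma_i$ satisfies $\operatorname{tr}\Gamma_i\le nP_i$. Apply Lemma 4 to $(X_i,S_i)$, obtaining $G_i,\Theta_i,A_i$ and constants $\phi_i,s_i,\sigma_i$. These constants lie in $[1/C,C]$. Write $\mu_i=1/(1+S_i)$ and $I_i=I(X_i;X_i+Z)$.

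Lemma 3, applied with the other users' messages fixed, gives
$$I_i\le\ln M_i\le I_i+O(\sqrt n).\tag{3}$$
By Lemma 4(i), it therefore suffices to show that
$$e:=\sum_i\mathbb E\big[2\operatorname{tr}\Theta_i-\|\Theta_i\|^2\big]-n\le O(\sqrt n).$$
We may assume $e>0$.

**Step 1: every error term is controlled by the overlap.** Define $c$ and $\Delta$ as in Lemma 5, and let $w=\sum_i\mathbb E\|\Theta_i-A_i\|^2$. Expanding $\|\Delta\|^2$ gives
$$e=2c-\|\Delta\|^2-w.$$
Hence each of $e$, $\|\Delta\|^2$ and $w$ is at most $2c$.

Take the projections $\Pi_i$ from Lemma 5, and put
$$v_i=\mathbb E\|\Theta_i-\Pi_i\|^2,\qquad q_i=\operatorname{tr}\big((I-\Pi_i)A_i\big)\ge0,\qquad e_i=2q_i-v_i.$$
Expanding $v_i$ shows that $\mathbb E[2\operatorname{tr}\Theta_i-\|\Theta_i\|^2]=\operatorname{tr}\Pi_i+e_i$. Thus
$$\sum_ie_i=e,\qquad I_i=\tfrac12\mu_i\operatorname{tr}\Gamma_i+\phi_i\operatorname{tr}\Pi_i+\phi_ie_i.\tag{4}$$

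We have $\sum_iv_i=w+\sum_i\|A_i-\Pi_i\|^2\le Cc$ and $2\sum_iq_i=e+\sum_iv_i$. Also $\mathbb E\|\Theta_i(I-\Pi_i)\|^2\le v_i$. Together with Lemma 4(ii), this yields
$$v_i,\quad q_i,\quad|e_i|,\quad\operatorname{tr}\big((I-\Pi_i)\Gamma_i\big)\ \le\ Cc.\tag{5}$$

**Step 2: a converse for dependent messages.** Relabel the users so that $\operatorname{tr}(A_1A_2)\ge c/N^2$. Take any coupling of $X_1$ and $X_2$, and keep the other users independent of this pair and of each other. Draw each $U_i$ from its conditional law given $X_i$, independently. Then
$$H(U)=\sum_i\ln M_i-I(X_1;X_2).$$

Let $K=\sum_i\mu_i\Pi_i$, so that $0\prec K\preceq I$. For every $x\in\mathbb R^n$,
$$D\big(\mathcal N(x,I)\,\|\,\mathcal N(0,K^{-1})\big)=\sum_i\phi_i\operatorname{tr}\Pi_i+\tfrac12\langle x,Kx\rangle .$$
The expectation of this quantity at $x=\sum_iX_i$ is an upper bound on $I(V;V+Z)$. Lemma 3, (3) and (4) now give
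$$\sum_i\phi_ie_i\le\tfrac12\sum_i\operatorname{tr}\big((K-\mu_iI)\Gamma_i\big)+\Lambda+O(\sqrt n),$$
where
$$\Lambda=\mathbb E\langle X_1,KX_2\rangle+I(X_1;X_2).$$
We have $K-\mu_iI\preceq C\delta(I-\Pi_i)$ and $|\phi_i-\phi(P)|\le C\delta$. By (5),
$$\phi(P)\,e\le C\delta c+\Lambda+O(\sqrt n).\tag{6}$$

**Step 3: a coupling with negative $\Lambda$.** Fix $0<\rho\le\frac12$. For each $\Pi\in\{\Pi_1,\,I-\Pi_1\}$ we define a coupling. Let $(G_1,G_2)$ be jointly Gaussian, with standard marginals and cross-covariance $-\rho\Pi$. Given this pair, draw $X_1$ and $X_2$ independently, each from its conditional law given its own $G_i$.

If $\Pi=I-\Pi_1$, use $I(X_1;X_2)\le I(X_1;G_2)$ and $\operatorname{tr}(\Pi A_1)=q_1$. If $\Pi=\Pi_1$, use $I(X_1;X_2)\le I(X_2;G_1)$ and $\operatorname{tr}(\Pi A_2)\le q_2$. In both cases Lemma 4(iv) and (5) give
$$I(X_1;X_2)\le C\rho^2c.$$

In a basis that diagonalizes $\Pi$, the coordinate pairs of $(G_1,G_2)$ are independent, with correlations $-\rho$ or $0$. So Hermite components of different degrees are uncorrelated, and those of degree $k$ have correlation at most $\rho^k$ in absolute value. For $k\ge2$ we have $\rho^k\le2\rho^2/k$. Lemma 4(iii) and Cauchy–Schwarz therefore give
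$$\mathbb E\langle X_1,KX_2\rangle\le-\rho\sigma_1\sigma_2\operatorname{tr}(A_1KA_2\Pi)+2\rho^2\sigma_1\sigma_2w.$$
The two choices of $\Pi$ sum to $I$. Hence one of the two couplings satisfies
$$\Lambda\le-\tfrac12\rho\sigma_1\sigma_2\operatorname{tr}(A_1KA_2)+C\rho^2c.\tag{7}$$

To estimate this trace, write $E_i=A_i-\Pi_i$. Since $\Pi_1\Pi_k\Pi_2=0$,
$$\operatorname{tr}(A_1\Pi_kA_2)=\operatorname{tr}(\Pi_1\Pi_kE_2)+\operatorname{tr}(E_1\Pi_k\Pi_2)+\operatorname{tr}(E_1\Pi_kE_2).$$
The three terms have absolute values at most $q_2$, $q_1$ and $\sqrt{v_1v_2}$. Each is at most $Cc$. Since $|\mu_k-\frac1{1+P}|\le\delta$,
$$\operatorname{tr}(A_1KA_2)\ge\frac{c}{N^2(1+P)}-C\delta c.\tag{8}$$

Combining (6), (7) and (8), there is $c_0=c_0(N,P)>0$ such that
$$\phi(P)\,e\le\big(C\delta+C\rho^2-c_0\rho\big)\,c+O(\sqrt n).$$
Choose $\rho$ with $C\rho\le c_0/2$, and then $\delta$ with $C\delta\le c_0\rho/2$. The bracket is nonpositive and $c\ge0$. This proves (a).

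### Parts (b) and (c)

Let $\mathcal O$ be the closed convex set of all $R\ge0$ that satisfy
$$\sum_i\frac1{\phi(S_i)}\Big(R_i-\frac{P_i}{2(1+S_i)}\Big)\le1\quad\text{whenever all }|S_i-P|<\delta .$$
Part (a), applied with error $(1+\varepsilon)/2$, gives $\mathcal T\subseteq\mathcal C_\varepsilon\subseteq\mathcal O$.

Let $R\in\mathcal O\cap\mathcal U$. Write $R_i=r_i(\alpha_i)$ and take $S_i=P_i/\alpha_i$. The $i$-th summand above equals $\alpha_i$. So $\sum_i\alpha_i\le1$ and $R\in\mathcal T$. This proves (b).

At $\alpha_i^*=P_i/P$, every derivative $r_i'(\alpha_i^*)$ equals $\phi(P)>0$, and $r_i''(\alpha_i^*)<0$. Since $\sum_i(\alpha_i-\alpha_i^*)\le0$, Taylor's theorem gives $b'>0$ such that
$$\sum_iR_i\le C_\Sigma-b'|R-R^*|^2$$
for all $R\in\mathcal O$ in some ball around $R^*$.

The set $\mathcal O$ is bounded and convex. So for one fixed $t>0$ and every $R\in\mathcal O$, the point $R^*+t(R-R^*)$ lies in $\mathcal O$ and in that ball. Applying the inequality at this point proves (c) with $b=tb'$. ∎

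**Remark (part (b) cannot be made global).** Take $N=2$, and let user 1 use a reliable code over $\{\pm\sqrt{P_1}\}$ at a fixed positive rate. Time division must then give user 1 a fixed share $\alpha>0$. This limits user 2 to rate $\frac{1-\alpha}2\ln P_2+O(1)$ as $P_2\to\infty$.

Instead, let user 2 use a Gilbert–Varshamov code of relative distance $\alpha/2$ over equally spaced amplitudes. Fix the spacing $L$ so that $\Pr(\sqrt{P_1}+|Z_1|\ge L/2)<\alpha/8$. Rounding and minimum-distance decoding recover user 2 with high probability, uniformly over message pairs. User 1 is decoded afterwards. User 2 now has rate at least $\frac{1-\alpha/2}2\ln P_2-O(1)$, which beats time division for large $P_2$.

## 4. Proof of Theorem 2

We use the alphabet $\{\pm1\}$. Let $p_a$ be the law on $\{\pm1\}$ with mean $a$. Define
$$T_\lambda(a,b)=\max_\pi\big\{\lambda\,\mathbb E_\pi[xy]-D(\pi\|p_a\otimes p_b)\big\},$$
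where $\pi$ ranges over the couplings of $p_a$ and $p_b$. This is the net gain from correlating two bits.

The next lemma collects this gain in every coordinate. It reveals the two codewords in opposite orders, a device that Rao and Yehudayoff [13] used for Fourier coefficients.

**Lemma 6.** Let $X,Y\in\{\pm1\}^n$ be independent. Put $a_j=\mathbb E[X_j\mid X_{>j}]$ and $b_j=\mathbb E[Y_j\mid Y_{<j}]$. For every real $\lambda$,
$$\ln\mathbb Ee^{\lambda\langle X,Y\rangle}\ge\sum_{j=1}^n\mathbb E\,T_\lambda(a_j,b_j).$$

*Proof.* Define
$$L_j(x_{\ge j},y_{<j})=\ln\mathbb E\Big[\exp\Big(\lambda\sum_{k\ge j}x_kY_k\Big)\,\Big|\,Y_{<j}=y_{<j}\Big],\qquad F_j=\mathbb EL_j(X_{\ge j},Y_{<j}).$$
Then $F_{n+1}=0$, and $F_1\le\ln\mathbb Ee^{\lambda\langle X,Y\rangle}$ by Jensen's inequality.

Condition on $(X_{>j},Y_{<j})$. The bits $X_j$ and $Y_j$ then have laws $p=p_{a_j}$ and $q=p_{b_j}$. For $y$ in the support of $q$, put $f(y)=L_{j+1}(X_{>j},(Y_{<j},y))$. This function does not depend on $X_j$.

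Let $\pi$ attain $T_\lambda(a_j,b_j)$. When $X_j=x$, Jensen's inequality gives
$$L_j=\ln\sum_yq(y)e^{\lambda xy+f(y)}\ge\sum_y\pi(y|x)\Big[\lambda xy+f(y)-\ln\frac{\pi(y|x)}{q(y)}\Big].$$
Average over $x\sim p$. Since the second marginal of $\pi$ is $q$, the right side becomes $T_\lambda(a_j,b_j)+\sum_yq(y)f(y)$. Hence $F_j\ge\mathbb ET_\lambda(a_j,b_j)+F_{j+1}$. Sum over $j$. ∎

**Lemma 7.** For $a,b\in[-1,1]$ and $\lambda\ge0$,
$$T_\lambda(a,b)+T_{-\lambda}(a,b)\ge\tfrac12(1-a^2)(1-b^2)\ln\cosh2\lambda.$$

*Proof.* If $|a|=1$ or $|b|=1$, both sides vanish. Otherwise the couplings are
$$\pi_{xy}=\tfrac14(1+ax+by+\theta xy),$$
with $\theta$ in a closed interval. Let $J(\theta)=D(\pi\|p_a\otimes p_b)$ and $W=\sum_{x,y}\pi_{xy}^{-1}$. Then $J''=W/16$, and $J'$ tends to $\pm\infty$ at the endpoints.

So the maximizer $\theta(\lambda)$ is smooth. Writing $T(\lambda)=T_\lambda(a,b)$, we have
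$$T(0)=0,\qquad T''=\theta'=16/W,\qquad T''(0)=(1-a^2)(1-b^2).$$

From now on primes denote derivatives in $\lambda$. Put $\omega_{xy}=1/(W\pi_{xy})$, which is a probability vector. From $(\pi_{xy}^{-1})'=-4xy\,\pi_{xy}^{-2}/W$ we get
$$(W^2)'=-8W^2\sum xy\,\omega_{xy}^2,\qquad(W^2)''=64W^2\sum\omega_{xy}^3.$$
Let $g=\sqrt W$, $t=\omega_{++}+\omega_{--}$, $\alpha=\omega_{++}\omega_{--}$ and $\beta=\omega_{+-}\omega_{-+}$. Then
$$\frac{g''}{4g}=4\sum\omega_{xy}^3-3\Big(\sum xy\,\omega_{xy}^2\Big)^2=1-12\big[(1-t)\alpha+t\beta+(\alpha-\beta)^2\big]\le1.$$

The even function $\bar g(\lambda)=\frac12(g(\lambda)+g(-\lambda))$ thus satisfies $\bar g''\le4\bar g$. It follows that $\bar g'\cosh2\lambda-2\bar g\sinh2\lambda$ is nonincreasing, and it vanishes at $0$. Hence $\bar g(\lambda)\le g(0)\cosh2\lambda$ for $\lambda\ge0$. By convexity of $z\mapsto z^{-2}$,
$$T''(\lambda)+T''(-\lambda)\ge\frac{32}{\bar g(\lambda)^2}\ge\frac{2T''(0)}{\cosh^22\lambda}.$$
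Integrate twice from $0$. ∎

Let $h(a)$ be the entropy of $p_a$ in bits.

**Lemma 8.** For $a,b\in[-1,1]$, we have $(1-a^2)(1-b^2)\ge h(a)+h(b)-1.11$.

*Proof.* For $x\in[0,1]$ put
$$d(x)=h(\sqrt x)-(1-x)=x-\frac1{\ln2}\sum_{k\ge1}\frac{x^k}{2k(2k-1)}.$$
This function is concave, and $d(x)\le0.28x$. Moreover,
$$d(0.64)<0.109,\qquad0<d'(0.64)=1-\tfrac58\log_23<0.01,\qquad d'(\tfrac{25}{36})=1-\tfrac3{10}\log_211<0.$$
So its maximum is attained in $[0.64,0.7]$, and the tangent at $0.64$ gives $d<0.11$.

With $x=a^2$ and $y=b^2$, the claim reads $d(x)+d(y)-xy\le0.11$. If $y\ge0.28$, then $d(x)\le xy$ and the claim follows. The case $x\ge0.28$ is symmetric. Otherwise the left side is at most
$$0.28(x+y)-xy=0.28^2-(0.28-x)(0.28-y)<0.11.\qquad∎$$

*Proof of Theorem 2.* Let $\mathcal A,\mathcal B\subseteq\{\pm1\}^n$ be uniquely decodable, with $|\mathcal A||\mathcal B|=2^{nR}$. Let $X$ and $Y$ be independent and uniform on these sets.

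We begin with van Tilborg's counting argument, in the weighted form used in [14]. Both $x+y$ and $x-y$ are injective on $\mathcal A\times\mathcal B$, since $x-y=x'-y'$ implies $x+y'=x'+y$.

The factor $e^{\lambda x_jy_j}$ equals $e^\lambda$ when $x_j-y_j=0$, and $e^{-\lambda}$ when $x_j-y_j=\pm2$. The same holds for $e^{-\lambda x_jy_j}$ as a function of $x_j+y_j$. Summing over all possible differences, or all possible sums, gives
$$2^{nR}\,\mathbb Ee^{\pm\lambda\langle X,Y\rangle}\le(e^\lambda+2e^{-\lambda})^n.\tag{9}$$

By the chain rule, $\sum_j\mathbb E[h(a_j)+h(b_j)]=nR$. With $\kappa=\frac14\log_2\cosh2\lambda$, Lemmas 6–8 give
$$\tfrac12\Big(\log_2\mathbb Ee^{\lambda\langle X,Y\rangle}+\log_2\mathbb Ee^{-\lambda\langle X,Y\rangle}\Big)\ge\kappa\,n\,(R-1.11).$$
Combining this with (9),
$$R+\kappa(R-1.11)\le\log_2(e^\lambda+2e^{-\lambda}).$$

Take $e^{2\lambda}=5/2$. Then $\kappa=\frac14\log_21.45>0.134$, and the right side is $\frac12\log_28.1<1.509$. Therefore
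$$R\le1.11+\frac{0.399}{1.134}<1.4619.\qquad∎$$

## 5. What remains open

Theorem 1 settles whether the two error criteria agree for the Gaussian channel, and it gives an open piece of the maximal-error boundary exactly. It does not determine the rest of that boundary, and I have not optimized $\delta$. Theorem 2 narrows the range for $C_{\rm add}$ but does not determine it.
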